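\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Critical fractional harmonic maps with measurable kernels]{Potential estimates and a sharp threshold for critical fractional harmonic maps with measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fractional $p$-harmonic maps in the critical case $p=n/s$, for energies with a measurable kernel and with a measure on the right-hand side. We prove pointwise estimates in terms of Wolff potentials, and deduce continuity and H\"older criteria. They hold for spheres and homogeneous targets for every $p$, and for every closed target when $p\le3$. The bound $3$ is optimal. For $p>3$, every ellipsoid that is not round is the target of a discontinuous critical point, for a kernel that is arbitrarily close to a constant and continuous on the diagonal. For each closed curve we determine the exact range of $p$ in which regularity holds.
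\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the regularity of fractional harmonic maps in the critical dimension, when the kernel of the energy is merely measurable. For maps into spheres, Kim, Nowak and Sire \cite{KNS} recently proved H\"older continuity when the right-hand side is in $L^\kappa$ with $\kappa>1$. We strengthen their theorem to a pointwise potential estimate that allows measures. We also determine exactly for which exponents the sphere can be replaced by an arbitrary closed manifold.

\subsection*{The setup}
Throughout, $n\ge1$, $s\in(0,1)$ and $p=n/s$. The target $\N\subset\R^N$ is a smooth compact submanifold without boundary, of dimension $m\ge1$. For $\Lambda\ge1$, let $\K_\Lambda$ be the set of measurable functions on $\R^n\times\R^n$ with $\Lambda^{-1}\le a(x,y)=a(y,x)\le\Lambda$. We write
\[
\delta f=f(x)-f(y),\qquad \bar f=\frac{f(x)+f(y)}2,\qquad J(\xi)=|\xi|^{p-2}\xi,\qquad d\nu=\frac{dx\,dy}{|x-y|^{2n}}.
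\]
For a ball $B$ and $a\in\K_\Lambda$, the energy and the operator are
\[
E(u;B)=\iint_{B\times B}|\delta u|^p\,d\nu,\qquad
\langle\LL_au,\psi\rangle=\iint_{\R^n\times\R^n}J(\delta u)\cdot\delta\psi\;a\,d\nu .
\]

\begin{definition}\label{def}
Let $\mu$ be a nonnegative Radon measure on an open set $\Omega\subset\R^n$. A measurable map $u:\R^n\to\N$ in $W^{s,p}_{\rm loc}(\Omega)$ is a \emph{weak solution in $\Omega$ with tension at most $\mu$} if
\[
|\langle\LL_au,\psi\rangle|\le\mu(B)\|\psi\|_{L^\infty}
\]
for every ball $B\Subset\Omega$ and every bounded $\psi\in W^{s,p}(\R^n;\R^N)$ that is compactly supported in $B$ and satisfies $\psi(x)\in T_{u(x)}\N$ a.e.
\end{definition}

For $\mu=0$ these are the critical points of $\iint|\delta u|^pa\,d\nu$ among maps into $\N$. The equation of \cite{KNS} is
\begin{equation}\label{eq:KNS}
\LL_au=|\mathbf d_{s,a}u|^pu+f,\qquad |u|=1,\qquad |\mathbf d_{s,a}u|^p(x)=\int_{\R^n}\frac{|\delta u|^p\,a(x,y)}{|x-y|^{2n}}\,dy .
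\end{equation}
Its first term on the right is normal to the sphere. Hence its weak solutions have tension at most $|f|\,dx$.

For $a\equiv1$ and $\mu=0$, regularity was proved by Da Lio and Rivi\`ere \cite{DLR1,DLR2} when $n=1$ and $p=2$, first for spheres and then for all closed targets. For general $p$ it was proved by Schikorra \cite{Sch} for spheres, and by Mazowiecka and Schikorra for homogeneous targets \cite{MS1} and for minimizers \cite{MS2}. Vincent \cite{Vin} studied minimizers and the unconstrained system.

For measurable kernels, the main theorem of \cite{KNS} says that solutions of \eqref{eq:KNS} with $f\in L^\kappa$ belong to $C^\vartheta_{\rm loc}$, provided that
\[
0<\vartheta=\frac{n-n/\kappa}{p-1}<\delta_0:=\min\Big\{\alpha,\frac n{p-1}\Big\}.
\]
Here $\alpha\in(0,1)$ is a H\"older exponent for the unconstrained system $\LL_av=0$. It is deduced there from an oscillation bound by a fractional maximal function of $|f|^\kappa$, with $\kappa>1$. Wolff potential estimates are known for unconstrained problems, by Kuusi, Mingione and Sire \cite{KMS} for scalar nonlocal equations and by Kuusi and Mingione \cite{KM} for the $p$-Laplace system.

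\subsection*{The results}
Fix a class $\K\subset\K_\Lambda$ that is weak-$*$ closed and invariant under translations and dilations of $\R^n$. Examples are $\K_\Lambda$, its translation-invariant kernels, and $\{1\}$. Let $\alpha_*=\alpha_*(n,s,m,\K)$ be the supremum of all $\vartheta\in(0,\min\{1,\frac n{p-1}\})$ with the following Liouville property: if $a\in\K$ and $v\in W^{s,p}_{\rm loc}(\R^n;\R^m)$ satisfy
\begin{equation}\label{eq:liou}
\LL_av=0\ \text{ in }\R^n,\qquad \fint_{B_R}|v|^p=O(R^{\vartheta p})\ \text{ as }R\to\infty,
\end{equation}
then $v$ is constant. Lemma \ref{lem:liou} shows that $\alpha_*>0$.

We measure oscillations by
\[
\osc(u;B)=\fint_B|u-(u)_B|,\qquad [u]_B=\sup_{B'\subset B}\osc(u;B'),\qquad
\Theta(x,R)=\sup_{t\ge R}\Big(\frac Rt\Big)^{\vartheta}[u]_{B_t(x)},
\]
where $B'$ ranges over balls. Note that $\Theta\le\operatorname{diam}\N$. Since $sp=n$, the Wolff potential of $\mu$ is
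\[
\W^\mu(x,R)=\int_0^R\mu(B_t(x))^{\frac1{p-1}}\,\frac{dt}t .
\]

For $p>3$ we need the following condition on the target:
\begin{equation}\tag{$\mathrm H_p$}\label{H}
\begin{gathered}
\text{there are smooth tangent fields $X_1,\dots,X_k$ on $\N$ that span every $T_q\N$ and satisfy}\\
|(q-q')\cdot(X_i(q)-X_i(q'))|\le c|q-q'|^{p+1}\qquad\text{for all }q,q'\in\N .
\end{gathered}
\end{equation}
If $\N$ is a sphere, or more generally an orbit of a compact subgroup of $O(N)$, then \eqref{H} holds for every $p$. Indeed, take $X_i(q)=A_iq$, where the $A_i$ form a basis of the Lie algebra. The left-hand side is then zero.

\subsection{Main regularity results}
Our first theorem is the potential estimate.

\begin{theorem}\label{thm:main}
Assume that $p\le3$, or that $\N$ satisfies \eqref{H}. Let $a\in\K$ and $0<\vartheta<\alpha_*$. There are positive constants $\epsilon_0$ and $c$, depending only on $n,s,\K,\N,\vartheta$, with the following property. Let $u$ be a weak solution in $\Omega$ with tension at most $\mu$. If $B_{2R}(x_0)\Subset\Omega$ and $E(u;B_R(x_0))\le\epsilon_0$, then for $0<r\le R$
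\begin{equation}\label{eq:decay}
[u]_{B_r(x_0)}\le c\Big(\frac rR\Big)^\vartheta\Theta(x_0,R)+c\sup_{r\le t\le R}\Big(\frac rt\Big)^{\vartheta}\mu(B_t(x_0))^{\frac1{p-1}} .
\end{equation}
If moreover $\W^\mu(x_0,2R)<\infty$, then $x_0$ is a Lebesgue point of $u$, and
\begin{equation}\label{eq:wolff}
|u(x_0)-(u)_{B_R(x_0)}|\le c\,\Theta(x_0,R)+c\,\W^\mu(x_0,2R).
\end{equation}
\end{theorem}

The energy condition holds for all small $R$, locally uniformly in $x_0$. So no smallness assumption is needed in the following consequence.

\begin{corollary}\label{cor:reg}
Assume that $p\le3$, or that $\N$ satisfies \eqref{H}. Let $a\in\K$, and let $u$ be a weak solution in $\Omega$ with tension at most $\mu$.
\begin{enumerate}
\item If $\W^\mu(\cdot,r)\to0$ locally uniformly as $r\to0$, then $u$ is continuous in $\Omega$. This applies to $\mu=|f|\,dx$ with $f\in L\log^\beta L$ and $\beta>p-1$.
\item If $0<\vartheta<\alpha_*$ and $\mu(B_r(x))\le Cr^{\vartheta(p-1)}$ for all $B_r(x)\subset\Omega$, then $u\in C^\vartheta_{\rm loc}(\Omega)$. This applies to $\mu=|f|\,dx$ with $f\in L^{\kappa,\infty}$ and $0<\vartheta=\frac{n-n/\kappa}{p-1}<\alpha_*$.
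\end{enumerate}
\end{corollary}

\begin{remark}
Letting the radius tend to infinity in the H\"older estimate for $\LL_av=0$ shows that $\alpha_*\ge\delta_0$. Thus, for every $n$ and $s$, Corollary \ref{cor:reg}(2) contains the main theorem of \cite{KNS}, and \eqref{eq:decay} gives its maximal function estimate at the endpoint $\kappa=1$. Even for spheres and $a\equiv1$, the power $\frac1{p-1}$ in the Wolff potential cannot be increased, and part (1) fails for every $\beta<p-1$; see Remark \ref{rem:sharp}.

The number $\alpha_*$ depends only on the unconstrained system, and we do not compute it in general. Known interior estimates give $\alpha_*=1$ for $p=2$ and translation-invariant kernels \cite{FR}. They give $\alpha_*=\min\{1,\frac n{p-1}\}$ for $m=1$, $p\ge2$ and $\K=\{1\}$ \cite{BLS}.
\end{remark}

\subsection{Sharpness of the range}
Let $\Gamma\subset\R^N$ be a smooth closed embedded curve with arclength parametrization $\gamma$. We define
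\[
p_\Gamma=2d-1,\qquad d=\inf\{j\ge2:\ |\gamma^{(j)}|\text{ is not constant}\}\in\{2,3,\dots,\infty\}.
\]
Thus $p_\Gamma=3$ exactly when the curvature of $\Gamma$ is not constant. This is the case for every plane curve other than a circle.

\begin{theorem}\label{thm:ex}
Let $\Gamma\subset\N$. Assume that, for each $q\in\Gamma$, every vector in $T_q\N$ that is orthogonal to $T_q\Gamma$ is orthogonal to all chords of $\Gamma$. If $p>p_\Gamma$, then for every $\Lambda>1$ there are $a\in\K_\Lambda$ and a weak solution $u$ in $B_1$ with $\mu=0$ such that $u$ is smooth outside the origin and
\[
u(B_r\setminus\{0\})=\Gamma\qquad\text{for every }r>0 .
\]
Moreover, $a(x,y)=1$ when $e^{-1}<|x|/|y|<e$, and $a(x,y)\to1$ as $(x,y)\to(0,0)$. In particular, $a$ is continuous at every point of the diagonal.
\end{theorem}

We call $\N$ \emph{regular} if all weak solutions with $\mu=0$ are continuous, for every $\Lambda$ and every $a\in\K_\Lambda$.

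\begin{corollary}\label{cor:class}
Let $n\ge1$ and $s\in(0,1)$.
\begin{enumerate}
\item All closed targets are regular if and only if $n/s\le3$.
\item For $n/s>3$, an ellipsoid in $\R^N$, $N\ge2$, is regular if and only if it is a round sphere.
\item A closed curve $\Gamma\subset\R^N$ is regular if and only if $n/s\le p_\Gamma$.
\end{enumerate}
In each of these regular cases the conclusions of Theorem \ref{thm:main} hold.
\end{corollary}

We do not classify all regular targets of dimension $m\ge2$ when $p>3$, and Theorem \ref{thm:ex} makes no claim about $a\equiv1$. Discontinuous solutions of $n$-Laplace systems with antisymmetric potentials were recently constructed in \cite{MaS,Schl}, and our profile resembles the slow spiral in \cite{MaS}. Those examples concern a larger class of systems than harmonic maps.

Let us explain where the number $3$ comes from. If $u$ has mean oscillation $M$, the equation has natural size $M^{p-1}$. We construct a bounded tangent field along $u$ that is monotone with respect to $u$, up to an error whose integral is of order $M^{\min\{2,p\}}$ times the energy. This error is negligible at small energy precisely when $p\le3$.

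The field takes the place of H\'elein's moving frame \cite{Hel}. It is obtained by transporting a vector from large to small scales with the classical bicycle equation, for which we refer to \cite{BLPT}. Under \eqref{H} we use the fields $X_i$ instead, following the use of Killing fields in \cite{Hel,MS1}. The subsequent compactness argument combines truncations, in the spirit of \cite{KM}, with a Liouville theorem, as in \cite{Ser}. For Theorem \ref{thm:ex} we prescribe $u$ and solve for $a$ by duality.

\section{Preliminaries}
In Sections 2--4 we fix $0<\vartheta<\min\{1,\frac n{p-1}\}$ and $p_0\in(1,p]$ with $\vartheta(p-1)<n/p_0$. Constants $c\ge1$, and those implicit in $O(\cdot)$, depend only on $n,s,\Lambda,\N,\vartheta$ unless stated otherwise. We write $B_r=B_r(0)$, $B^2=B\times B$ and $p'=p/(p-1)$. Definition \ref{def} and the energy are invariant under translations and dilations, with $\mu$ replaced by its image measure.

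Let $\pi$ be the nearest point projection onto $\N$. Let $\Pi_q$ be the orthogonal projection onto $T_q\N$, and $\Pi_q^\perp=I-\Pi_q$. We denote by $d\Pi_q(\xi)$ the derivative of $\Pi\circ\pi$ at $q$ in the direction $\xi\in\R^N$. Then
\begin{equation}\label{eq:geo}
\Pi_q\,d\Pi_q(\xi)\,\Pi_q=0,\qquad |\Pi_q^\perp(q'-q)|\le c|q'-q|^2\qquad(q,q'\in\N).
\end{equation}
We will repeatedly use the product rule $\delta(fg)=\bar f\,\delta g+\bar g\,\delta f$, the bound $|\delta(\eta^p)|\le c(\overline{\eta^p})^{1/p'}|\delta\eta|$ for $\eta\ge0$, and the local integrability of $|x|^{p-2n}$, which holds because $p>n$.

\subsection{Mean oscillation and tails}
By Jensen's inequality, $\osc(u;B)^p\le\fint_B\fint_B|\delta u|^p\le cE(u;B)$. Hence, for maps into $\N$,
\begin{equation}\label{eq:theta}
\Theta(x,r)\le cE(u;B_R(x))^{1/p}+c(r/R)^\vartheta\qquad(0<r\le R).
\end{equation}
We will mostly work under the normalization
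\begin{equation}\label{eq:M}
[u]_{B_R}\le MR^\vartheta\qquad\text{for all }R\ge1 .
\end{equation}
The John--Nirenberg inequality and a dyadic summation then give
\begin{equation}\label{eq:JN}
\fint_{B_R}|u-(u)_{B_1}|^k\le c_k(MR^\vartheta)^k\qquad(R\ge1,\ k>0).
\end{equation}

\begin{lemma}\label{lem:far}
Assume \eqref{eq:M}. If $\psi$ is supported in $B_r$ with $r\le3/4$, then
\[
\iint_{\R^{2n}\setminus B_{r+1/4}^2}|\delta u|^{p-1}|\delta\psi|\,d\nu\le cM^{p-1}\|\psi\|_{L^{p_0}} .
\]
\end{lemma}
\begin{proof}
Since $\vartheta(p-1)<n$, summing \eqref{eq:JN} over dyadic annuli gives, for $x\in B_r$,
\[
\int_{|y|\ge r+1/4}\frac{|u(x)-u(y)|^{p-1}}{|x-y|^{2n}}\,dy\le c|u(x)-(u)_{B_1}|^{p-1}+cM^{p-1}.
\]
Multiply by $|\psi(x)|$, integrate, and use H\"older's inequality and \eqref{eq:JN}.
\end{proof}

\subsection{A Liouville theorem}
The next lemma is proved by Widman's hole-filling argument.

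\begin{lemma}\label{lem:liou}
The exponent $\alpha_*$ is bounded below by a positive number that depends only on $n,s,\Lambda$.
\end{lemma}
\begin{proof}
Let $v$ satisfy \eqref{eq:liou} with $\vartheta\le s/2$, and put $E(R)=E(v;B_R)$. In this proof the constants depend only on $n,s,\Lambda$. Take $\eta\in C_c^\infty(B_{3R/2};[0,1])$ with $\eta=1$ on $B_R$ and $|\nabla\eta|\le c/R$. Testing with $\eta^pv$ gives the usual Caccioppoli inequality, and with it $E(R)=O(R^{\vartheta p})$. So $S=\sup_{R\ge1}R^{-\vartheta p}E(R)$ is finite. For $R\ge1$, the bound $\fint_B\fint_B|\delta v|^p\le cE(v;B)$ and a dyadic summation give
\[
\iint_{B_{3R/2}\times(\R^n\setminus B_{2R})}|\delta v|^p\,d\nu\le c\sum_{k\ge1}2^{-nk}k^p\,2^{k\vartheta p}SR^{\vartheta p}\le cSR^{\vartheta p}.
\]
Let $w=v-(v)_{B_{2R}\setminus B_R}$ and $\Delta=E(2R)-E(R)$. Then $\fint_{B_{2R}}|w|^p\le c\Delta$. We test with $\eta w$. Since $\delta(\eta w)=\delta v$ on $B_R^2$, H\"older's and Young's inequalities yield
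\[
E(R)\le c\Delta+c\Delta^{1/p}(SR^{\vartheta p})^{1/p'}\le c_1\Delta+\tfrac12SR^{\vartheta p}.
\]
Thus $(1+c_1)S\le(2^{\vartheta p}c_1+\frac12)S$. For small $\vartheta$ this forces $S=0$.
\end{proof}

\section{Construction of a test field}
No equation is used in this section. We assume that $u:\R^n\to\N$ satisfies \eqref{eq:M} with $0<M\le M_0$, and that $E(u;B_5)\le1$. Here $M_0<1/2$ is a sufficiently small constant.

\subsection{An extension}
We use the standard projected mollification of a map of small mean oscillation, as in \cite{BN}. Fix a mollifier $\varphi\in C_c^\infty(B_{1/2})$ and a smooth $\xi_0:[0,2]\to[0,1]$ with $\xi_0=1$ on $[0,1]$ and $\xi_0=0$ near $2$. For $x\in B_1$ and $0<t\le2$ put
\[
U(x,t)=\pi\Big((u)_{B_5}+\xi_0(t)\big(u*\varphi_t(x)-(u)_{B_5}\big)\Big),\qquad
e(x,t)=\osc(u;B_{2t}(x))+Mt .
\]
The argument of $\pi$ is within distance $cM$ of $\N$, so $U$ is well defined and smooth. It is constant near $t=2$, and $U(x,t)\to u(x)$ as $t\to0$ for a.e.\ $x$. Differentiating the mollifier gives, for $x,z\in B_1$,
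\begin{equation}\label{eq:grad}
t'|\nabla U(z,t')|\le c\,e(x,t)\le cM\qquad\text{if }|z-x|\le t'\text{ and }\tfrac34t'\le t\le t'\le2 ,
\end{equation}
where $\nabla$ includes the derivative in the last variable. For $0<r\le2$ we define
\[
\ell(x,r)=\int_0^re(x,t)\frac{dt}t,\qquad
\varrho(x,r)=\int_0^2\min\Big\{\Big(\frac rt\Big)^{\frac s2},\Big(\frac rt\Big)^{\frac{1+s}2}\Big\}e(x,t)\frac{dt}t .
\]
Finally, for $x,y\in B_1$ and $r=|x-y|$, we set
\[
\rho=\varrho(x,r)+\varrho(y,r),\qquad D=M\rho .
\]
Let $P_{xy}$ be the polygonal path through $(y,0),(y,r),(x,r),(x,0)$, and let $L_{xy}$ be the length of its image under $U$.

\begin{lemma}\label{lem:ext}
We have
\begin{equation}\label{eq:rho}
\iint_{B_1^2}\rho^p\,d\nu\le c\,(E(u;B_5)+M^p),
\end{equation}
and for a.e.\ $x,y\in B_1$,
\begin{equation}\label{eq:len}
|\delta u|\le L_{xy}\le c\rho,\qquad |\delta u|^2\le L_{xy}^2\le cD .
\end{equation}
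Moreover, there is a function $\ell_0$ with
\begin{equation}\label{eq:ell}
\ell(\cdot,2)\le cM\log(1/M)+\ell_0,\qquad \|\ell_0\|_{L^p(B_1)}\le cM^p .
\end{equation}
\end{lemma}
\begin{proof}
Jensen's inequality, Fubini's theorem and $p>n$ give
\begin{equation}\label{eq:trace}
\int_{B_1}\int_0^2\big(t^{-s}e(x,t)\big)^p\,\frac{dt}t\,dx\le c\,(E(u;B_5)+M^p).
\end{equation}
The function $r^{-s}\varrho(x,r)$ is the convolution of $t^{-s}e(x,t)$, with respect to $dt/t$, with the integrable kernel $\min\{\tau^{-s/2},\tau^{(1-s)/2}\}$. So \eqref{eq:rho} follows from Young's convolution inequality and polar coordinates.

By \eqref{eq:grad}, $L_{xy}\le c\ell(x,r)+c\ell(y,r)$. Clearly $\ell(x,r)\le\varrho(x,r)$. Since $e\le cM$, we also have
\[
\ell(x,r)^2=2\int_0^re(x,t)\int_t^re(x,t')\frac{dt'}{t'}\frac{dt}t\le cM\int_0^r\log\Big(\frac rt\Big)e(x,t)\frac{dt}t\le cM\varrho(x,r).
\]
This proves \eqref{eq:len}. Finally, H\"older's inequality and \eqref{eq:trace} give $\|\ell(\cdot,r)\|_{L^p(B_1)}\le cr^s$. Taking $\ell_0=\ell(\cdot,M^{p/s})$, we obtain \eqref{eq:ell}.
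\end{proof}

\subsection{Transport across scales}
Let $F:\R^N\times\R^k\to\R^{k\times N}$ be smooth, with $F$ and its first derivatives bounded, and let $Y_0\in\R^k$. For each $x\in B_1$ we solve
\begin{equation}\label{eq:ode}
\partial_tY=F(U,Y)\,\partial_tU,\qquad Y(x,2)=Y_0 .
\end{equation}
By \eqref{eq:grad} and \eqref{eq:ell}, the limit $Y(x)=\lim_{t\to0}Y(x,t)$ exists a.e., and $|Y(x)-Y_0|\le c\ell(x,2)$. Here and in the next lemma, $c$ and $M_0$ also depend on $F$. The lemma says that the transport is independent of the path up to second order.

\begin{lemma}\label{lem:transport}
For a.e.\ $x,y\in B_1$ we have $|\delta Y-F(u(y),Y(y))\,\delta u|\le cD$. In particular, $|\delta Y|\le c(|\delta u|+D)$.
\end{lemma}
\begin{proof}
Put $Z_i=\partial_{x_i}Y-F(U,Y)\partial_{x_i}U$. It vanishes at $t=2$. When we differentiate in $t$ and use \eqref{eq:ode}, the second derivatives of $U$ cancel:
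\[
\partial_tZ_i=\partial_{x_i}\big[F(U,Y)\big]\partial_tU-\partial_t\big[F(U,Y)\big]\partial_{x_i}U .
\]
Substituting $\partial_{x_i}Y=Z_i+F\partial_{x_i}U$, we get
\[
|\partial_tZ|\le c|\partial_tU||Z|+c|\nabla U|^2\le \frac{cM}t|Z|+c|\nabla U|^2 .
\]
Let $z$ lie on the segment from $y$ to $x$, and let $r=|x-y|$. Gronwall's inequality and \eqref{eq:grad} give
\[
r|Z(z,r)|\le cM\int_r^2\Big(\frac rt\Big)^{1-cM}e(x,t)\frac{dt}t\le cD,
\]
provided that $cM_0\le(1-s)/2$.

Along $P_{xy}$ we therefore have $dY=F(U,Y)\,dU$, up to a term of total variation at most $cD$. In particular, $(U,Y)$ stays within distance $c(L_{xy}+D)$ of $(u(y),Y(y))$. If $D>1$, this and \eqref{eq:len} already prove the claim. If $D\le1$, freezing $F$ at the initial point costs at most $cL_{xy}(L_{xy}+D)\le cD$, again by \eqref{eq:len}.
\end{proof}

\subsection{An almost monotone field}
The following proposition is the only place where the hypothesis on $p$ and $\N$ enters.

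\begin{proposition}\label{prop:field}
Assume that $p\le3$, or that $\N$ satisfies \eqref{H}. There are functions $\psi:B_1\to\R^N$ and $h:B_1\to[0,\infty)$ such that $\psi\in T_u\N$ a.e.,
\begin{equation}\label{eq:size}
|\psi|\le c\min\{1,h\},\qquad h\le c\ell(\cdot,2),\qquad |\delta\psi|+|\delta h|\le c(|\delta u|+D),
\end{equation}
and, a.e.\ in $B_1^2$,
\begin{equation}\label{eq:mono}
J(\delta u)\cdot\delta\psi\ge c^{-1}\mathbf 1_G|\delta u|^p-cM^{p-1}\rho^p,\qquad
G:=\{(x,y):\min\{h(x),h(y)\}\le\tfrac12\}.
\end{equation}
\end{proposition}

\begin{proof}
In both cases we take $h=|Y-Y_0|$ for a solution of \eqref{eq:ode}, and $\psi$ is a bounded Lipschitz function of $(u,Y)$ that vanishes when $Y=Y_0$. So \eqref{eq:size} follows from Lemma \ref{lem:transport}.

Fix a small constant $D_0\in(0,1)$. If $D\ge D_0$, then \eqref{eq:mono} is trivial, because $u$ and $\psi$ are bounded and $1\le cD^p\le cM^{p-1}\rho^p$. We may thus assume $D<D_0$. Then $|\delta u|$ and $|\delta Y|$ are small. Moreover, in Lemma \ref{lem:transport} we may evaluate $F$ at any point within distance $c(|\delta u|+D)$ of $(u(y),Y(y))$.

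\smallskip
\textbf{The case $p\le3$.} Write $Y=(V,Y')\in\R^N\times\R$ and let $Y_0=(0,1)$. For $q\in\N$ and $|Y|\le1$ define
\[
F(q,Y)\xi=\big(d\Pi_q(\xi)V+\xi,\,0\big)-(\xi\cdot V)\,Y ,
\]
and extend $F$ smoothly with compact support. We claim that the manifold
\[
\{(q,Y):q\in\N,\ V\in T_q\N,\ |Y|=1\}
\]
is invariant under $\dot Y=F(q,Y)\dot q$ when $\dot q\in T_q\N$. Indeed, at its points \eqref{eq:geo} gives $Y\cdot\dot Y=0$ and $\Pi_q^\perp\dot V=d\Pi_q(\dot q)V$, which are the conditions for tangency. Hence $|Y|=1$ and $V\in T_u\N$. We take $\psi=V$.

Let $o$ be the midpoint of the short geodesic between $u(x)$ and $u(y)$. Taylor expansion at $o$ gives
\[
|\Pi_o^\perp\delta u|\le c|\delta u|^3,\qquad \Pi_{u(x)}+\Pi_{u(y)}-2\Pi_o=O(|\delta u|^2).
\]
Since $V$ is tangent along $u$, we have $\bar V=\overline{\Pi_u}\,\bar V+\frac14\,\delta(\Pi_u)\,\delta V$. Consequently
\begin{equation}\label{eq:normal}
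|\Pi_o^\perp\bar V|\le c|\delta u|^2+c|\delta u||\delta V|\le cD .
\end{equation}
Put
\[
w=(\delta u,0)-(\delta u\cdot\bar V)\bar Y,\qquad \mathbf n=d\Pi_o(\delta u)\,\Pi_o\bar V .
\]
Then $|w|+|\mathbf n|\le c|\delta u|$, and $\mathbf n$ is normal to $\N$ at $o$ by \eqref{eq:geo}. Lemma \ref{lem:transport}, with $F$ evaluated at $(o,\bar Y)$, gives
\[
\delta Y=w+(\mathbf n,0)+O(D).
\]
Because $\mathbf n$ is normal at $o$, \eqref{eq:normal} implies
\[
|w\cdot(\mathbf n,0)|\le|\mathbf n|\big(|\Pi_o^\perp\delta u|+|\delta u||\Pi_o^\perp\bar V|\big)\le c|\delta u|^2D .
\]
Now $|Y|=1$ gives $\bar Y\cdot\delta Y=0$. Therefore
\[
\delta u\cdot\delta\psi=w\cdot\delta Y\ge|w|^2-c|w|D-c|\delta u|^2D\ge\tfrac12|w|^2-cD\min\{D,|\delta u|\},
\]
where we used $|\delta u|^2\le c\min\{D,|\delta u|\}$. On $G$ we have $|\bar V|\le\frac34$, and so $|w|\ge(1-|\bar V|^2)|\delta u|\ge\frac7{16}|\delta u|$. Finally,
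\[
|\delta u|^{p-2}D\min\{D,|\delta u|\}\le
\begin{cases}D^p=M^p\rho^p&\text{if }p\le2,\\
|\delta u|^{p-2}D^2\le cM^2\rho^p&\text{if }p\ge2 .\end{cases}
\]
For $p\le3$, both bounds are at most $cM^{p-1}\rho^p$. This proves \eqref{eq:mono}.

\smallskip
\textbf{The case \eqref{H}.} Let $Y_0=0\in\R^k$ and $F(q,Y)\xi=(X_i(q)\cdot\xi)_{i=1}^k$, with the $X_i$ extended smoothly with compact support. Define
\[
T(Y)=\Big(1-(1+|Y|)^{-\frac1{p-1}}\Big)\frac Y{|Y|},\qquad \psi=\sum_iT_i(Y)X_i(u).
\]
The map $T$ is bounded and $C^1$, with $T(0)=0$. Its derivative is symmetric, with eigenvalues between $c^{-1}(1+|Y|)^{-p'}$ and $c(1+|Y|)^{-1}$.

Let $\omega=(\overline{X_i(u)}\cdot\delta u)_{i=1}^k$. Lemma \ref{lem:transport} gives $\delta Y=\omega+O(D)$. Since the $X_i$ span the tangent spaces and $\delta u$ is small, $c^{-1}|\delta u|\le|\omega|\le c|\delta u|$. By the product rule and \eqref{H},
\[
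\delta u\cdot\delta\psi=\omega\cdot\delta(T(Y))+O(|\delta u|^{p+1}).
\]
For $\tau\in[0,1]$ put $b_\tau=(1+|Y(y)+\tau\,\delta Y|)^{-1}$. Then
\begin{align*}
|\delta u|^{p-2}\,\omega\cdot\delta(T(Y))&\ge\int_0^1\big(c^{-1}b_\tau^{p'}|\delta u|^p-c\,b_\tau|\delta u|^{p-1}D\big)\,d\tau\\
&\ge c^{-1}|\delta u|^p\int_0^1b_\tau^{p'}\,d\tau-cD^p ,
\end{align*}
by Young's inequality. On $G$ we have $b_\tau\ge c^{-1}$. By \eqref{eq:len}, the remaining error satisfies $|\delta u|^{2p-1}\le c\rho D^{p-1}=cM^{p-1}\rho^p$. This proves \eqref{eq:mono}.
\end{proof}

\section{Decay estimates}
In this section we assume that $p\le3$, or that $\N$ satisfies \eqref{H}. We first show that $u$ almost solves the unconstrained system, once the interactions within a small set are removed.

\begin{proposition}\label{prop:almost}
Let $u$ be a weak solution in a neighbourhood of $\overline{B_5}$ with tension at most $\mu$. Assume \eqref{eq:M} with $0<M\le M_0$, and $E(u;B_5)\le1$. Put
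\[
\mathcal R=\mu(B_1)+M^{p-1}\big(E(u;B_5)+M^{1/2}\big).
\]
There is a function $\chi:B_1\to[0,1]$ with $|\{\chi\ne1\}|\le cM$ such that
\begin{equation}\label{eq:almost}
\Big|\iint_{B_{1/2}^2}\bar\chi\,J(\delta u)\cdot\delta\phi\;a\,d\nu\Big|\le c\,\mathcal R\,\|\phi\|_{L^\infty}+cM^{p-1}\|\phi\|_{L^{p_0}}
\end{equation}
for every bounded $\phi\in W^{s,p}(\R^n;\R^N)$ supported in $B_{1/4}$.
\end{proposition}

\begin{proof}
Let $\psi,h,G$ be as in Proposition \ref{prop:field}. By \eqref{eq:rho}, \eqref{eq:len}, \eqref{eq:ell} and \eqref{eq:size}, both $\psi$ and $h$ lie in $W^{s,p}(B_1)$, and
\begin{equation}\label{eq:small}
\begin{gathered}
\|\psi\|_{L^p(B_1)}\le cM\log(1/M),\qquad |\{h>\tfrac14\}|\le cM^{p^2},\\
\iint_{B_1^2}(M^{p-1}\rho^p+D^p)\,d\nu\le c\mathcal R .
\end{gathered}
\end{equation}

Take $\eta\in C_c^\infty(B_{3/4};[0,1])$ with $\eta=1$ on $B_{1/2}$, and test with $\eta^p\psi$. By \eqref{eq:mono}, Lemma \ref{lem:far} and \eqref{eq:small},
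\[
\iint_G\overline{\eta^p}\,|\delta u|^p\,d\nu\le c\mathcal R+c\iint_{B_1^2}(\overline{\eta^p})^{1/p'}|\delta u|^{p-1}|x-y||\bar\psi|\,d\nu .
\]
We split the last integral. By Young's inequality, the part over $G$ is absorbed on the left, at the cost of $c\|\psi\|_{L^p}^p\le cM^{p-1/2}$. Outside $G$ we have $h(x)>\frac12$. By H\"older's inequality, this part is at most
\[
cE(u;B_1)^{1/p'}|\{h>\tfrac12\}|^{1/p}\le cM^p .
\]
Therefore
\begin{equation}\label{eq:trunc}
\iint_{G\cap B_{1/2}^2}|\delta u|^p\,d\nu\le c\mathcal R .
\end{equation}

Now let $\chi=\chi_0(h)$, where $\chi_0:[0,\infty)\to[0,1]$ is Lipschitz, equal to $1$ on $[0,\frac14]$ and equal to $0$ on $[\frac12,\infty)$. We test with $\chi\Pi_u\phi$. Outside $G$ we have $\chi(x)=\chi(y)=0$. On $G$, \eqref{eq:size} and \eqref{eq:geo} give
\[
|\delta(\chi\Pi_u)|\le c(|\delta u|+D),\qquad |\overline{\chi\Pi_u}\,\delta u-\bar\chi\,\delta u|\le c|\delta u|^2 .
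\]
It follows that
\[
\big|J(\delta u)\cdot\delta(\chi\Pi_u\phi)-\bar\chi\,J(\delta u)\cdot\delta\phi\big|\le c\|\phi\|_{L^\infty}\mathbf 1_G\,(|\delta u|^p+D^p).
\]
Integrating over $B_{1/2}^2$ and using \eqref{eq:trunc}, \eqref{eq:small} and Lemma \ref{lem:far}, we obtain \eqref{eq:almost}.
\end{proof}

From now on, $\vartheta<\alpha_*$ and $a\in\K$, and the constants may depend on $\K$.

\begin{lemma}\label{lem:blowup}
There is a constant $L\ge2$ with the following property. Let $u$ be a weak solution in a neighbourhood of $\overline{B_L}$ with tension at most $\mu$. If \eqref{eq:M} holds and
\[
0<M\le\frac1L,\qquad E(u;B_L)\le\frac1L,\qquad \mu(B_L)\le\frac{M^{p-1}}L,
\]
then $\osc(u;B_1)\le M/4$.
\end{lemma}

\begin{proof}
Suppose that for every integer $L=j\ge2$ there is a counterexample $u_j,a_j,\mu_j,M_j$. Let $q_j\in\N$ be a point nearest to $(u_j)_{B_1}$, and put $v_j=(u_j-q_j)/M_j$. Since $|q_j-(u_j)_{B_1}|\le M_j$, \eqref{eq:JN} gives
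\begin{equation}\label{eq:moments}
\fint_{B_R}|v_j|^k\le c_kR^{\vartheta k}\quad(R\ge1,\ k>0),\qquad \osc(v_j;B_1)>\tfrac14 .
\end{equation}
We may assume that $q_j\to q$ and that $a_j\to a\in\K$ weakly-$*$.

Fix $R\ge1$. Below, $o(1)$ refers to $j\to\infty$ with $R$ fixed. For large $j$ we apply Proposition \ref{prop:almost} to $u_j(4R\,\cdot)$, with $M=(4R)^\vartheta M_j$. We obtain functions $\chi_j$ with $|\{\chi_j\ne1\}|\to0$ such that
\begin{equation}\label{eq:vj}
\Big|\iint_{B_{2R}^2}\bar\chi_j\,J(\delta v_j)\cdot\delta\phi\;a_j\,d\nu\Big|\le o(1)\|\phi\|_{L^\infty}+cR^{\vartheta(p-1)-n/p_0}\|\phi\|_{L^{p_0}}
\end{equation}
for all bounded $\phi\in W^{s,p}$ supported in $B_R$.

\smallskip
\textbf{Step 1: a weighted energy bound.} For $k\ge1$ put
\[
T_k(v)=\frac v{(1+|v|^2/k^2)^{1/2}},\qquad H_{j,k}=\Big(1+\frac{|v_j(x)|^2+|v_j(y)|^2}{k^2}\Big)^{3/2}.
\]
Then $|T_k(v)|\le\min\{k,|v|\}$ and $\delta v_j\cdot\delta(T_k(v_j))\ge|\delta v_j|^2/H_{j,k}$. Take $\eta\in C_c^\infty(B_R;[0,1])$ with $\eta=1$ on $B_{R/2}$, and use $\phi=\eta^pT_k(v_j)$ in \eqref{eq:vj}. By Young's inequality, the term containing $\delta(\eta^p)$ is absorbed at the cost of
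\[
c\iint_{B_{2R}^2}H_{j,1}^{p-1}\big(|v_j(x)|+|v_j(y)|\big)^p|x-y|^p\,d\nu .
\]
By \eqref{eq:moments}, this is at most a constant $c_R$ independent of $j$ and $k$. Hence
\begin{equation}\label{eq:weighted}
\iint_{B_{R/2}^2}\bar\chi_j\,\frac{|\delta v_j|^p}{H_{j,k}}\,d\nu\le c_R+k\,o(1).
\end{equation}

\smallskip
\textbf{Step 2: compactness.} For $0<r<R/4$ we have
\[
\int_{B_{R/4}}\fint_{B_r(x)}|v_j(x)-v_j(y)|\,dy\,dx\le c_Rr^s+o(1).
\]
Indeed, where $\chi_j(x)=1$ we have $\bar\chi_j\ge\frac12$, and we use H\"older's inequality, \eqref{eq:weighted} with $k=1$, and \eqref{eq:moments}. The remaining points $x$ contribute at most $c|\{\chi_j\ne1\}|^{1/2}\|v_j\|_{L^2(B_R)}=o(1)$.

For fixed $r$, the averages of $v_j$ over $B_r(\cdot)$ are precompact in $L^1(B_{R/4})$. Hence so are the $v_j$. As $R$ is arbitrary, a subsequence converges to some $v$, a.e.\ and in every $L^k_{\rm loc}(\R^n)$ with $k<\infty$. The limit satisfies the growth bound in \eqref{eq:moments}, and $\osc(v;B_1)\ge\frac14$. Since $|\Pi_{q_j}^\perp v_j|\le cM_j|v_j|^2$, it takes values in $T_q\N\cong\R^m$.

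For each fixed $R$, we may pass to a further subsequence with $\chi_j\to1$ a.e. We apply Fatou's lemma to \eqref{eq:weighted}, and then let $k\to\infty$. This shows that $v\in W^{s,p}_{\rm loc}(\R^n)$.

\smallskip
\textbf{Step 3: the limit equation.} Let $\phi\in C_c^\infty(B_{R/4};\R^N)$. The functions
\[
f_j=\bar\chi_j\,J(\delta v_j)\cdot\delta\phi\,|x-y|^{-2n}
\]
converge a.e. We claim that they are equi-integrable on $B_{2R}^2$. For measurable $S\subset B_{R/2}^2$, H\"older's inequality and \eqref{eq:weighted} give
\[
\iint_S|f_j|\,dx\,dy\le c_{R,\phi}\Big(\iint_SH_{j,1}^{p-1}|x-y|^{p-2n}\,dx\,dy\Big)^{1/p}.
\]
By \eqref{eq:moments} and $p>n$, the last integrand is bounded in $L^{1+\sigma}(B_{R/2}^2)$ for some $\sigma>0$. Outside $B_{R/2}^2$, we have $|x-y|\ge R/4$ wherever $\delta\phi\ne0$, so \eqref{eq:moments} suffices there.

Thus $f_j$ converges in $L^1(B_{2R}^2)$, and we may pass to the limit in \eqref{eq:vj}:
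\[
\Big|\iint_{B_{2R}^2}J(\delta v)\cdot\delta\phi\;a\,d\nu\Big|\le cR^{\vartheta(p-1)-n/p_0}\|\phi\|_{L^{p_0}} .
\]
Letting $R\to\infty$ with $\phi$ fixed, we find $\LL_av=0$ in $\R^n$. Since $\vartheta<\alpha_*$, the function $v$ is constant. This contradicts $\osc(v;B_1)\ge\frac14$.
\end{proof}

We can now prove the regularity results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $x_0=0$, and write $\Theta(r)=\Theta(0,r)$ and $g(t)=\mu(B_t)^{1/(p-1)}$. Let $L$ be as in Lemma \ref{lem:blowup}. By \eqref{eq:theta}, we can fix $\epsilon_0\le1/L$ and $\tau\le1/(2L)$ such that $\Theta(r)\le1/(4L)$ for $r\le\tau R$. We claim that
\begin{equation}\label{eq:step}
[u]_{B_r}\le\tfrac12\Theta(r)+c\,g(2Lr)\qquad(0<r\le\tau R).
\end{equation}
Put $M=2\Theta(r)+L^{1/(p-1)}g(2Lr)$. If $M=0$, there is nothing to prove. If $M>1/L$, then $g(2Lr)\ge c^{-1}$, and \eqref{eq:step} holds because $u$ is bounded.

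Otherwise, let $B_{r'}(z)\subset B_r$. For $t\ge1$ we have $B_{tr'}(z)\subset B_{2tr}$, and so
\[
[u]_{B_{tr'}(z)}\le(2t)^\vartheta\Theta(r)\le Mt^\vartheta .
\]
Also $B_{Lr'}(z)\subset B_{2Lr}\subset B_R$. Thus Lemma \ref{lem:blowup} applies to $u(z+r'\cdot)$, and gives $\osc(u;B_{r'}(z))\le M/4$. This proves \eqref{eq:step}.

For $r\le\tau R$, we split the supremum that defines $\Theta(r)$ at $t=\tau R$. For $r\le t\le\tau R$ we use \eqref{eq:step} and $(r/t)^\vartheta\Theta(t)\le\Theta(r)$. We obtain
\[
\Theta(r)\le c\Big(\frac rR\Big)^\vartheta\Theta(R)+\tfrac12\Theta(r)+c\sup_{r\le t\le R}\Big(\frac rt\Big)^\vartheta g(t).
\]
Since $\Theta(r)$ is finite, \eqref{eq:decay} follows for $r\le\tau R$. For $\tau R\le r\le R$ it is trivial.

As $g$ is nondecreasing, summing \eqref{eq:decay} over dyadic radii gives
\[
\sum_{k\ge0}\osc(u;B_{2^{-k}R})\le c\Theta(R)+c\sum_{k\ge0}\sum_{i=0}^k2^{-(k-i)\vartheta}g(2^{-i}R)\le c\Theta(R)+c\W^\mu(0,2R).
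\]
If the right-hand side is finite, the averages $(u)_{B_{2^{-k}R}}$ form a Cauchy sequence. Hence $0$ is a Lebesgue point, and \eqref{eq:wolff} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reg}]
By \eqref{eq:theta}, $\Theta(\cdot,R)\to0$ locally uniformly in $\Omega$ as $R\to0$. In case (1), \eqref{eq:wolff} therefore shows that $u$ is a locally uniform limit of the continuous functions $x\mapsto(u)_{B_R(x)}$. If $f\in L\log^\beta L$, splitting at the level $|f|=r^{-n/2}$ gives $\int_{B_r(x)}|f|\le C|\log r|^{-\beta}$ for small $r$. This suffices when $\beta>p-1$.

In case (2), \eqref{eq:decay} gives $\osc(u;B_r(x))\le C'r^\vartheta$ locally uniformly, and Campanato's theorem applies. If $f\in L^{\kappa,\infty}$ with $\kappa>1$, then $\int_{B_r(x)}|f|\le Cr^{n-n/\kappa}$.
\end{proof}

\section{Discontinuous solutions}
In this section, constants may also depend on $\Gamma$ and on the exponent $\beta$ chosen below.

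\subsection{Chords of a curve}
We begin with two expansions. Put
\[
g(\theta,h)=J\big(\gamma(\theta)-\gamma(\theta+h)\big)\cdot\gamma'(\theta).
\]

\begin{lemma}\label{lem:chord}
Let $d\ge2$ be an integer such that $|\gamma^{(j)}|$ is constant for $1\le j<d$. Put $l=2d-1$ and $b=(|\gamma^{(d)}|^2)'$. There are constants $C_1\ne0$ and $C_2$ such that, uniformly in $\theta$ and $h$,
\begin{align}
\big(\gamma(\theta+h)-\gamma(\theta)\big)\cdot\big(\gamma'(\theta+h)-\gamma'(\theta)\big)&=C_1b(\theta)h^{l+1}+O(|h|^{l+2}),\label{eq:ch1}\\
g(\theta,h)+g(\theta,-h)&=C_2b(\theta)|h|^{p-1+l}+O(|h|^{p+l}).\label{eq:ch2}
\end{align}
\end{lemma}
\begin{proof}
It suffices to consider small $h$. Put $G_{ij}=\gamma^{(i)}\cdot\gamma^{(j)}$ for $i,j\ge1$, so that $G_{ij}'=G_{i+1,j}+G_{i,j+1}$. If the entries with $i+j=k$ are constant, then those with $i+j=k+1$ agree up to alternating signs. By symmetry, they vanish if $k+1$ is odd, and they equal $\pm|\gamma^{((k+1)/2)}|^2$ if $k+1$ is even. By induction, $G_{ij}$ is constant for $i+j<2d$, and $G_{ij}=(-1)^{i-d}|\gamma^{(d)}|^2$ for $i+j=2d$.

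Taylor expansion at the midpoint $\sigma=\theta+h/2$ now gives
\[
A(\sigma,h):=|\gamma(\sigma+\tfrac h2)-\gamma(\sigma-\tfrac h2)|^2=P(h)+\frac{2(-1)^{d-1}}{(2d)!}|\gamma^{(d)}(\sigma)|^2h^{2d}+h^{2d+2}\Psi(\sigma,h).
\]
Here $P(h)=h^2+O(h^4)$ is an even polynomial, and $\Psi$ is smooth. The left-hand side of \eqref{eq:ch1} equals $\frac12\partial_\sigma A$. This proves \eqref{eq:ch1} with $C_1=(-1)^{d-1}/(2d)!$.

Similarly,
\[
\tfrac1pA^{p/2}=|h|^p\big(P_1(h)+C_1|\gamma^{(d)}(\sigma)|^2h^{2d-2}+h^{2d}\Psi_1(\sigma,h)\big),
\]
with $P_1$ an even polynomial and $\Psi_1$ smooth. The function $g$ is obtained by applying $\frac12\partial_\sigma-\partial_h$ and setting $\sigma=\theta+h/2$. The terms that are odd in $h$ cancel in \eqref{eq:ch2}, and we find $C_2=-(p+2d-3)C_1$.
\end{proof}

\subsection{The radial ansatz}
Assume that $p>l:=p_\Gamma$. Then the periodic function $b$ has mean zero and is not identically zero. Fix
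\[
\frac1p<\beta<\frac1l,\qquad \eps(t)=t^{-\beta},\qquad \lambda(t)=\eps(t)+\frac1{t\,\eps(t)^l}.
\]
Note that $\lambda(t)\to0$ as $t\to\infty$. Let $\Phi\in C^\infty(\R)$ be nondecreasing, constant for $t\le0$, and such that $\Phi'=\eps$ for $t\ge1$. We define
\[
u(x)=\gamma(\Phi(t)),\qquad t=\log(1/|x|).
\]
Since $\Phi(t)\to\infty$, every punctured ball about the origin is mapped onto $\Gamma$.

For integrands that depend only on $|x|$ and $|y|$, the measure $d\nu$ becomes $K(t-t')\,dt\,dt'$, where
\[
K(\tau)=\iint_{\mathbb S^{n-1}\times\mathbb S^{n-1}}\frac{d\xi\,d\xi'}{(2\cosh\tau-2\,\xi\cdot\xi')^n}.
\]
This function is even, positive, and continuous away from $0$. It is $O(|\tau|^{-n-1})$ near $0$ and $O(e^{-n|\tau|})$ at infinity. Since $p>n$ and $\beta p>1$,
\begin{equation}\label{eq:finite}
\iint_{\R^{2n}}|\delta u|^p\,d\nu\le\int_\R|\tau|^pK(\tau)\,d\tau\int_\R|\Phi'|^p\,dt<\infty .
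\end{equation}

For $\zeta\in C_c^\infty(2,\infty)$, put $\psi_\zeta=\zeta(t)\gamma'(\Phi(t))$ and $S\zeta(t,t')=J(\delta u)\cdot\delta\psi_\zeta$. By symmetry,
\[
\langle\LL_1u,\psi_\zeta\rangle=\int\mathcal T\zeta\,dt,\qquad
\mathcal T(t)=2\,\mathrm{p.v.}\!\int_\R g\big(\Phi(t),\Phi(t+\tau)-\Phi(t)\big)K(\tau)\,d\tau .
\]
For $|\tau|\le t/2$, the increment $\Phi(t+\tau)-\Phi(t)$ is comparable to $\eps\tau$, and differs from it by $O(\eps\tau^2/t)$. Since $|\partial_hg|\le c|h|^{p-2}$, we get
\begin{equation}\label{eq:freeze}
g\big(\Phi(t),\Phi(t+\tau)-\Phi(t)\big)=g(\Phi(t),\eps\tau)+O(\eps^{p-1}|\tau|^p/t).
\end{equation}
The range $|\tau|>t/2$ contributes $O(e^{-nt/2})$. So \eqref{eq:ch2} shows that the principal value converges locally uniformly, and that for some constant $C_3$
\begin{equation}\label{eq:tension}
\mathcal T=\eps^{p-1+l}\big(C_3\,b(\Phi)+O(\lambda)\big).
\end{equation}

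\subsection{A rigidity inequality}
For large $j$, define $t_j$ by $\Phi(t_j)=j\operatorname{length}(\Gamma)$. We put
\[
I_j=[t_j,t_{j+1}],\qquad Q_j=\{(t,t')\in I_j\times I_j:1\le|t-t'|\le5\},\qquad \eps_j=\eps(t_j),\qquad\lambda_j=\lambda(t_j).
\]
The length $|I_j|$ is comparable to $1/\eps_j$. On $I_j$ we have $\eps=\eps_j(1+O(\lambda_j))$, and $\lambda$ is comparable to $\lambda_j$.

The next lemma rests on the following fact: when $b\not\equiv0$, one cannot slide the points of $\Gamma$ along $\Gamma$ without changing the lengths of short chords.

\begin{lemma}\label{lem:rigid}
For all large $j$ and all smooth $\zeta$,
\[
\Big|\int_{I_j}\mathcal T\zeta\,dt\Big|\le c\lambda_j\iint_{Q_j}|S\zeta|\,K(t-t')\,dt\,dt' .
\]
\end{lemma}
\begin{proof}
We drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$. Write $\mathbf t=\gamma'(\Phi)$. On $Q$ we have $\delta u\cdot\bar{\mathbf t}=\eps(t-t')(1+o(1))$, and the product rule gives
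\[
S\zeta=|\delta u|^{p-2}(\delta u\cdot\bar{\mathbf t})\,\sigma,\qquad
\sigma=\delta\zeta+\omega\bar\zeta,\qquad \omega=\frac{\delta u\cdot\delta\mathbf t}{\delta u\cdot\bar{\mathbf t}} .
\]
Thus $|S\zeta|$ is comparable to $\eps^{p-1}|\sigma|$ on $Q$. By \eqref{eq:ch1},
\begin{equation}\label{eq:omega}
\omega(t,t')=C_1\,b(\Phi(t))\,\eps^l(t-t')^l+o(\eps^l).
\end{equation}
Define
\[
\Sigma=\iint_Q|\sigma|,\qquad A_0=\int_I|\zeta|,\qquad A_1=\iint_Q|\delta\zeta|,\qquad A_2=\int_I|\zeta-(\zeta)_I| .
\]
We first note that
\begin{equation}\label{eq:three}
A_1\le\Sigma+c\eps^lA_0,\qquad A_2\le\frac c\eps A_1,\qquad A_0\le c\int_I|b(\Phi)||\zeta|+cA_2 .
\end{equation}
The first inequality follows from \eqref{eq:omega}. For the second, divide $I$ into equal intervals of length in $[1,\frac54]$. The product of two of these intervals lies in $Q$ if their indices differ by $2$ or $3$. Any two intervals are joined by a chain of such steps. So the averages of $\zeta$ over any two intervals differ by at most $cA_1$, and the oscillations within the intervals sum to at most $cA_1$. The third inequality holds because $\fint_I|b(\Phi)|\ge c^{-1}$.

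Next, let $t\in I$ and $\tau_1,\tau_2\in[1,2]$. Put $t'=t\pm\tau_1$ and $t''=t'\pm\tau_2$, with the plus sign on the left half of $I$ and the minus sign on the right half. In the expression
\[
\sigma(t,t')+\sigma(t',t'')-\sigma(t,t'')
\]
the terms $\delta\zeta$ cancel. By \eqref{eq:omega}, the expression equals
\[
\Big(\pm C_1b(\Phi(t))\big((\tau_1+\tau_2)^l-\tau_1^l-\tau_2^l\big)+o(1)\Big)\eps^l\zeta(t)+O\Big(\eps^l\big(|\zeta(t)-\zeta(t')|+|\zeta(t)-\zeta(t'')|\big)\Big).
\]
Since $l\ge3$, we have $(\tau_1+\tau_2)^l-\tau_1^l-\tau_2^l\ge6$. Integrating in $t,\tau_1,\tau_2$ gives
\[
\eps^l\int_I|b(\Phi)||\zeta|\le c\Sigma+c\eps^lA_1+o(\eps^l)A_0 .
\]
Together with \eqref{eq:three}, this yields $\eps^lA_0\le c\Sigma+o(\eps^l)A_0$. Hence, for large $j$,
\begin{equation}\label{eq:A}
A_0\le c\eps^{-l}\Sigma,\qquad A_2\le c\eps^{-1}\Sigma .
\end{equation}

Finally, $\int_Ib(\Phi)\Phi'\,dt=0$, because $b$ has mean zero. So \eqref{eq:tension} gives $|(\mathcal T)_I|\le c\lambda\eps^{p-1+l}$, and also $|\mathcal T|\le c\eps^{p-1+l}$ on $I$. By \eqref{eq:A} and $\eps^{l-1}\le\lambda$, we conclude that
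\[
\Big|\int_I\mathcal T\zeta\,dt\Big|\le c\eps^{p-1+l}(A_2+\lambda A_0)\le c\lambda\eps^{p-1}\Sigma .
\]
Since $K(t-t')\ge c^{-1}$ on $Q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Fix a large $j_0$. Equip $Q=\bigcup_{j\ge j_0}Q_j$ with the measure $\lambda_jK(t-t')\,dt\,dt'$ on $Q_j$. By Lemma \ref{lem:rigid}, the map
\[
S\zeta|_Q\longmapsto-\int\mathcal T\zeta\,dt,\qquad \zeta\in C_c^\infty(t_{j_0},\infty),
\]
is a well-defined linear functional on a subspace of $L^1(Q)$. Its norm is at most a constant $c$ that does not depend on $j_0$. By the Hahn--Banach theorem, there is a measurable function $a_1$, vanishing outside $Q$, such that
\[
|a_1|\le c\lambda_j\ \text{ on }Q_j,\qquad \iint S\zeta\;a_1K(t-t')\,dt\,dt'=-\int\mathcal T\zeta\,dt
\]
for all such $\zeta$. Since $S\zeta$ is symmetric, we may take $a_1$ symmetric. Define
\[
a(x,y)=1+a_1\big(\log(1/|x|),\log(1/|y|)\big).
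\]
As $\lambda_j\to0$, we have $a\in\K_\Lambda$ if $j_0$ is large enough. The other stated properties of $a$ are clear. By construction, $\langle\LL_au,\psi_\zeta\rangle=0$ for all $\zeta\in C_c^\infty(t_{j_0},\infty)$.

It remains to pass to general test functions in $\Omega=\{|x|<e^{-t_{j_0}}\}$. By \eqref{eq:finite}, $\LL_au$ is continuous on $W^{s,p}(\R^n)$. Let $\psi$ be as in Definition \ref{def}. Since $sp=n$, points have zero capacity. That is, there are smooth cutoffs $0\le\eta_i\le1$, equal to $1$ near $0$ and with supports shrinking to $0$, such that $\|\eta_i\|_{W^{s,p}}\to0$. As $\psi$ is bounded, $\eta_i\psi\to0$ in $W^{s,p}$. So we may assume that $\psi$ vanishes near $0$.

By the hypothesis on $\Gamma$, the component of $\psi$ orthogonal to $\gamma'(\Phi)$ is orthogonal to every $\delta u$, and contributes nothing. We may thus assume that $\psi=\tilde\zeta(x)\gamma'(\Phi)$, and by mollification that $\tilde\zeta\in C_c^\infty(\Omega\setminus\{0\})$. Both $u$ and $a$ are invariant under $O(n)$, so $\tilde\zeta$ can be replaced by its average over $O(n)$. This is the case already treated. Hence $u$ is a weak solution in $\Omega$ with $\mu=0$. A dilation takes $\Omega$ to $B_1$.
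\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
All targets when $p\le3$, and round spheres for all $p$, are regular by Corollary \ref{cor:reg} and Lemma \ref{lem:liou}. If $\N=\Gamma$ and $p\le p_\Gamma$, then \eqref{eq:ch1} shows that the unit tangent field satisfies \eqref{H}. When $p_\Gamma=\infty$, we use \eqref{eq:ch1} with any $d\ge\max\{2,(p+1)/2\}$. If $\N=\Gamma$ and $p>p_\Gamma$, Theorem \ref{thm:ex} applies. This proves (3).

An ellipsoid that is not round can be written as $\{\sum_ix_i^2/c_i^2=1\}$ with $c_1\ne c_2$. Its section $\Gamma$ by the $(x_1,x_2)$-plane has $p_\Gamma=3$. Along $\Gamma$ we have $T_q\N=T_q\Gamma\oplus(\{0\}\times\R^{N-2})$. So Theorem \ref{thm:ex} applies for every $p>3$, which proves (1) and (2).
\end{proof}

\begin{remark}\label{rem:sharp}
The same computation shows that the condition on the data is sharp, for every $p=n/s$. Let $a\equiv1$, let $\gamma$ be a great circle of the unit sphere, and let $\Phi(t)=\log t$ for $t\ge1$, so that $\eps=1/t$. Then \eqref{eq:finite} holds, and so does \eqref{eq:freeze}, since the increments there are at most $\log2$. The function $g(\theta,h)=-|2\sin(h/2)|^{p-2}\sin h$ is odd in $h$. Hence $|\mathcal T(t)|\le ct^{-p}$.

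By the approximation argument above, near the origin $u$ has tension at most $\mu=f\,dx$, where
\[
f(x)=c\,|x|^{-n}\big|\log|x|\big|^{-p},\qquad \mu(B_r)\le c|\log r|^{1-p}.
\]
Thus $f\in L\log^\beta L$ for every $\beta<p-1$, and $\int_0\mu(B_r)^\sigma\,dr/r<\infty$ for every $\sigma>\frac1{p-1}$. Nevertheless, the origin is not a Lebesgue point of $u(x)=\gamma(\log\log(1/|x|))$.
\end{remark}

\end{document}
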